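\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\newtheorem*{theoremE}{Theorem E}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\newcommand{\Scal}{\mathcal S}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[Stretching and Doubling]{Scalar Curvature Width Inequalities via Stretching and Doubling}
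\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21; Secondary 53C23, 49Q05}

\begin{abstract}
We determine the closed manifolds \(Y\) over which Gromov's sharp cube inequality holds. In every total dimension at least five, it holds on \(Y\times[-1,1]^k\) if and only if \(Y\times\T^k\) admits no metric of positive scalar curvature. This extends the inequalities of Bi--Zhu and Bi beyond enlargeable bases. It also shows that the band width conjecture, the Rosenberg--Stolz conjecture for \(Y\times\R\), and the \(S^1\)-stability conjecture are equivalent. We prove all three for spin and for oriented totally non-spin \(Y\) of dimension eleven, the first dimension not covered by generic regularity.
\end{abstract}

\maketitle

\section{Introduction}

Let \(Y\) be a closed manifold of dimension \(n-1\ne4\) with no metric of positive scalar curvature. Gromov's band width conjecture \cite[Conjecture C]{Gromov2018} predicts that a metric on \(Y\times[-1,1]\) with \(R\ge n(n-1)\) has width at most \(2\pi/n\). R\"ade \cite{Rade} proved this for orientable \(Y\) and \(n\le7\) using \(\mu\)-bubbles. Cecchini \cite{Cecchini} proved it for spin manifolds with nonzero Rosenberg index; see also Zeidler \cite{Zeidler}. Gromov \cite{Gromov2023} formulated a version for cubes, which Wang--Xie--Yu \cite{WXY} proved in the spin case.

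Here we find the exact class of bases over which these inequalities hold. Write \(I=[-1,1]\). For a metric on \(Y\times I^k\), let \(d_i\) be the distance between the two faces on which the \(i\)-th coordinate is \(\pm1\).

\begin{theoremA}
Let \(Y\) be a closed connected manifold, let \(k\ge1\), and assume \(n=\dim Y+k\ge5\). The following are equivalent.
\begin{enumerate}
\item[(i)] \(Y\times\T^k\) admits no metric of positive scalar curvature.
\item[(ii)] Every metric on \(Y\times I^k\) with \(R\ge\sigma\) satisfies
\[
 \sigma\le4\pi^2\,\frac{n-1}{n}\sum_{i=1}^kd_i^{-2}.
\]
\end{enumerate}
If \(k=1\), they are also equivalent to the following.
\begin{enumerate}
\item[(iii)] \(Y\times\R\) admits no complete metric of positive scalar curvature.
\end{enumerate}
\end{theoremA}

There is no spin or orientability assumption, and the constant is optimal when \(Y\) is a torus. Rosenberg's \(S^1\)-stability conjecture \cite{Rosenberg} asserts (i) for \(k=1\) whenever \(Y\) has no metric of positive scalar curvature and \(\dim Y\ne4\). Rosenberg and Stolz \cite{RS} conjectured (iii); see \cite{CRZ} for orientable \(Y\) and \(n\le7\). Theorem A shows that these two conjectures and Gromov's are the same statement for each \(Y\) of dimension at least five. It also gives the correct band inequality for \(\dim Y=4\), where \(S^1\)-stability fails.

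The closest earlier work uses the minimal hypersurface descent of Schoen--Yau \cite{SY79}, continued through singular sets. Building on conformal blow-up methods for the positive mass theorem, including that of Brendle--Wang \cite{BW}, Bi and Zhu \cite[Theorem B]{BZ} proved a cube inequality over enlargeable bases in all dimensions. Their constant is sharp for \(n\le13\). Bi \cite{Bi} obtained the sharp constant in every dimension when the base is a point, and enlargeable bases reduce to this case as in \cite[Section 5]{BZ}. Jia \cite{Jia} adapted the descent to show that Schoen--Yau--Schick manifolds have no metric of positive scalar curvature. These arguments end in dimension one or two, where only homological information about the base survives. Theorem A turns any obstruction on the closed manifold \(Y\times\T^k\) into the sharp inequality. For example, with \cite{Jia} it gives (ii) over Schoen--Yau--Schick bases.

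Our proof never lowers the dimension. Suppose first that a band is too wide and contains a smooth \(\mu\)-bubble \(\Sigma\). The double of a thin slab around \(\Sigma\) is \(\Sigma\times S^1\), which has a warped metric of positive scalar curvature. This is Gromov's torical symmetrization \cite{Gromov2018}. If \(\Sigma\) is singular, so is \(\Sigma\times S^1\), but a slab around \(\Sigma\) can still have smooth boundary. We exploit this in two operations.

The first is \emph{stretching}. It makes a band arbitrarily wide at exactly the cost predicted by the sharp inequality. We use the Jang equation with the capillary term of Schoen--Yau \cite{SY81}, whose solutions are smooth in every dimension. The usual graph metric would worsen the constant in the remaining directions. We therefore cap the amount of stretching and add a conformal correction. Related graph deformations appear in \cite{BK,OAIgraph}.

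The second is \emph{doubling}. We find a smooth slab that becomes mean convex after a change of weight. Its boundary comes from Gromov's smoothing of singular bubbles \cite{Gromov2014}. That smoothing gives no control of area, so it cannot be used where the mean curvature is negative. We first make the mean curvature positive at all singular points, by a monotone iteration that affects only a set of small volume.

We use the weighted scalar curvature of \cite{BZ}. On an \(n\)-manifold and for \(\lambda<1/n\), it is
\[
 \Scal_f^\lambda(g)=R_g+2\Delta_gf-(1+b_\lambda)|df|_g^2,
 \qquad b_\lambda=\frac{\lambda}{1-n\lambda}.
\]
For \(\lambda=1/n\), the function \(f\) is constant and \(\Scal_f^\lambda(g)=R_g\). The two operations give the following result.

\begin{theoremB}
Let \((X^n,g)\), \(n\ge3\), be a compact connected Riemannian manifold, possibly with corners. Let
\[
 \tau=(\tau_1,\dots,\tau_k):(X,\partial X)\to(I^k,\partial I^k)
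\]
be continuous and smooth on \(X^\circ\), with \(0\) as a regular value. Assume the faces \(B_i^\pm=\tau_i^{-1}(\pm1)\) are nonempty, and put \(d_i=\dist_g(B_i^-,B_i^+)\). Suppose \(0\le\lambda\le1/n\) and \(\Scal_f^\lambda(g)\ge\sigma\), and set
\[
 \sigma_*=\sigma-4\pi^2(1-\lambda)\sum_{i=1}^kd_i^{-2}.
\]
For every \(\eps>0\) there is a closed framed submanifold \(N^n\subset X^\circ\times\T^k\), framed cobordant to \(\tau^{-1}(0)\times\T^k\), with a metric \(g_N\) and a function \(f_N\) such that
\[
 \Scal_{f_N}^0(g_N)\ge\sigma_*-\eps.
\]
The projection \((N,g_N)\to(X,g)\) is homotopic to a \(1\)-Lipschitz map.
\end{theoremB}

A closed oriented manifold \(Y\) is \emph{rationally essential} if its fundamental class has nonzero image in \(H_*(B\pi_1Y;\mathbb Q)\). This includes all aspherical ones. A recent OpenAI preprint \cite{OAI} proves that no rationally essential manifold has positive scalar curvature. We use that theorem only in Theorem C(i) and in the last sentence of Theorem D. For \(\rho:X\to S^2\), let \(\operatorname{sys}_2(X,\rho)\) be the infimum of the masses of integral \(2\)-cycles on which \(\rho\) has nonzero degree.

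\begin{theoremC}
In the setting of Theorem B, let \(X\) be oriented.
\begin{enumerate}
\item[(i)] If \(Y\) is rationally essential and some map \((F_Y,\tau):X\to Y\times I^k\) has nonzero relative degree, then \(\sigma_*\le0\).
\item[(ii)] If some map \((\rho,\tau):X\to S^2\times I^{n-2}\) has nonzero relative degree and \(\sigma_*>0\), then \(\operatorname{sys}_2(X,\rho)\le8\pi/\sigma_*\).
\end{enumerate}
\end{theoremC}

Part (ii) extends \cite[Theorem C]{BZ} to all \(0\le\lambda\le1/n\). The doubling operation also applies to complete manifolds.

\begin{theoremD}
Let \((M^n,g)\), \(n\ge3\), be complete and connected, with \(\Scal_f^0(g)>0\). Every compact subset of \(M\) lies in the interior of a compact smooth domain whose double admits a metric of positive scalar curvature. In particular, if \(Y^n\) is rationally essential and \(M'\) is any connected oriented \(n\)-manifold, then \(Y\#M'\) has no complete metric of positive scalar curvature.
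\end{theoremD}

Such domains are known in low dimensions; see Chen \cite{Chen}. For aspherical \(Y\) and \(n\le5\), the last statement is due to Chen--Chu--Zhu \cite{CCZ}.

For oriented \(Y\) with \(5\le\dim Y\le10\), \(S^1\)-stability follows from surgery and the generic regularity of minimizing hypersurfaces \cite{CMS,CMSW}. Theorem D lets us go one dimension further.

\begin{theoremE}
Let \(Y\) be a closed connected oriented \(11\)-manifold which is spin or has non-spin universal cover. If \(Y\times S^1\) admits a metric of positive scalar curvature, so does \(Y\). Hence the band width and Rosenberg--Stolz conjectures hold for \(Y\).
\end{theoremE}

\begin{remark}
Theorem A falls short of Gromov's conjecture exactly by \(S^1\)-stability, which we do not prove for \(\dim Y\ge12\). We also do not treat the negative values of \(\lambda\) allowed in \cite{BZ,Bi}. A preprint of Xu \cite{Xu} announces \(S^1\)-stability when \(\chi(Y)=0\), including all odd dimensions at least five; LeBrun \cite{LeBrun} gave counterexamples with \(\chi(Y)=0\) in dimension four. We make no use of \cite{Xu}.
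\end{remark}

Section~\ref{sec:weighted} contains the curvature computations. Section~\ref{sec:stretch} carries out the stretching, and Section~\ref{sec:domains} constructs the domains to be doubled. Theorems A--D are proved in Section~\ref{sec:cube} and Theorem E in Section~\ref{sec:eleven}.

\section{Weighted scalar curvature}\label{sec:weighted}

Throughout, \(n\ge3\). We write \(d\mu_f=e^{-f}d\mu_g\), \(\Div_fv=\Div v-v(f)\) and \(\Delta_f=\Div_f\nabla\). Integrals, including those over hypersurfaces, carry the weight \(e^{-f}\) unless another measure is shown. For a hypersurface with unit normal \(\nu\), put \(H_f=H-\nu f\), where \(H=\Div\nu\). On a boundary, \(\nu\) points outward.

The function \(\Scal_f^\lambda(g)\) does not decrease when \(\lambda\) decreases. The metric \(e^{-2f/(n-1)}g\) has scalar curvature
\begin{equation}\label{eq:psc}
 e^{2f/(n-1)}\Bigl(\Scal_f^0(g)+\frac{|df|^2}{n-1}\Bigr),
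\end{equation}
so \(\Scal_f^0(g)>0\) yields a metric of positive scalar curvature.

\subsection{Changes of weight and conformal changes}

Fix \(0\le\lambda<1/n\), and put
\[
 \gamma=\frac{\lambda}{1-\lambda}\le\frac1{n-1},\qquad c_\lambda=\frac{1-n\lambda}{1-\lambda}.
\]

\begin{lemma}\label{lem:change}
Let \(\varphi\) and \(w\) be smooth and positive.
\begin{enumerate}
\item[(i)] Let \(0<a\le4\) and \(f'=f-\frac a2\log\varphi\). Put \(\lambda'=(4-a)\lambda/(4-a+a\lambda)\), with \(\lambda'=0\) if \(a=4\). Then
\[
 \Scal_{f'}^{\lambda'}(g)\ge\Scal_f^\lambda(g)-a\varphi^{-1}\Delta_f\varphi.
\]
\item[(ii)] If \(\hat g=w^{2\gamma}g\) and \(\hat f=f-c_\lambda\log w\), then
\[
 w^{2\gamma}\Scal_{\hat f}^\lambda(\hat g)=\Scal_f^\lambda(g)-2w^{-1}\Delta_fw+(1+\gamma)|d\log w|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The right side of (i) equals
\[
 \Scal_{f'}^0(g)-b_\lambda|df|^2-\frac{4-a}{a}|d(f'-f)|^2.
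\]
For \(\lambda>0\) and \(a<4\) we have \(b_{\lambda'}^{-1}=b_\lambda^{-1}+a/(4-a)\), and (i) follows from Cauchy--Schwarz. In the other cases \(b_{\lambda'}=0\).

For (ii), put \(\phi=\log w\) and \(c=c_\lambda\). The standard conformal formulas give
\[
\begin{split}
 w^{2\gamma}\Scal_{\hat f}^\lambda(\hat g)={}&\Scal_f^\lambda(g)-2[(n-1)\gamma+c]\Delta\phi+2[(n-2)\gamma+(1+b_\lambda)c]\langle df,d\phi\rangle\\
 &-[(n-1)(n-2)\gamma^2+2(n-2)\gamma c+(1+b_\lambda)c^2]\,|d\phi|^2.
\end{split}
\]
The three brackets equal \(1\), \(1\) and \(1-\gamma\).
\end{proof}

\subsection{Stretching along a gradient}

Consider a metric \(e^{2m}du^2+g_u\). Let \(\nu=e^{-m}\partial_u\), and let \(B\) be the second fundamental form of the level sets of \(u\). Primes denote operators on these level sets. The Gauss equation and the variation of mean curvature give
\begin{align}
 \Scal_f^\lambda(g)&=\Scal'-2\bigl(\Delta'_fm+|\nabla'm|^2\bigr)-2\nu H_f-H_f^2-|B|^2-b_\lambda(\nu f)^2,\label{eq:level}\\
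 \Delta_f\phi&=\Delta'_f\phi+\langle\nabla'm,\nabla'\phi\rangle+\nu\nu\phi+H_f\,\nu\phi,\label{eq:laplace}
\end{align}
where \(\Scal'=R'+2\Delta'f-(1+b_\lambda)|\nabla'f|^2\) depends only on the induced data.

Now let \(u\) be any smooth function and \(0<\eps<1\). Define
\begin{equation}\label{eq:data}
\begin{gathered}
 \psi=(1+|du|^2)^{-1/2},\qquad v=\sqrt{1-\eps^2}\,\psi\nabla u,\\
 \beta^2=1-|v|^2=\eps^2+(1-\eps^2)\psi^2,\qquad w=\beta/\eps,\\
 g_v=g+\beta^{-2}v^\flat\otimes v^\flat,\qquad\hat g=w^{2\gamma}g_v,\qquad\hat f=f-c_\lambda\log w.
\end{gathered}
\end{equation}
Then \(\psi\le\beta\le1\le w\) and \(\hat g\ge g_v\ge g\). Moreover,
\begin{equation}\label{eq:measure}
 g_v^{-1}=g^{-1}-v\otimes v,\qquad e^{-\hat f}d\mu_{\hat g}=\eps^{-1}w^\gamma d\mu_f.
\end{equation}

\begin{proposition}\label{prop:pointwise}
With \(p=\Div_fv\), computed in the metric \(g\), we have
\[
 w^{2\gamma}\Scal_{\hat f}^\lambda(\hat g)\ge\Scal_f^\lambda(g)+2v(p)+\Bigl(\frac1{1-\lambda}-2\beta^2\Bigr)p^2+\frac12|d\log w|_{g_v}^2.
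\]
\end{proposition}

\begin{proof}
Equality holds in the interior of \(\{du=0\}\). By continuity we may therefore assume \(du\ne0\). Put \(m=-\log|du|\), \(y=|v|\) and \(\dot y=\nu y\). Then
\[
 v=y\nu,\qquad p=\dot y+yH_f,\qquad\beta\,\nu\beta=-y\dot y.
\]
Passing from \(g\) to \(g_v\) replaces \(m\) by \(m-\log\beta\) and multiplies \(\nu\), \(B\) and \(H_f\) by \(\beta\). So \eqref{eq:level} and \eqref{eq:laplace} give
\[
\begin{split}
 \Scal_f^\lambda(g_v)-\Scal_f^\lambda(g)={}&2\Delta'_f\log\beta+4\langle\nabla'm,\nabla'\log\beta\rangle-2|\nabla'\log\beta|^2\\
 &+2y^2\nu H_f+2y\dot yH_f+y^2\bigl(H_f^2+|B|^2+b_\lambda(\nu f)^2\bigr),\\
 \beta^{-1}\Delta_f^{g_v}\beta={}&\Delta'_f\log\beta+\langle\nabla'm,\nabla'\log\beta\rangle-\nu(y\dot y)-y\dot yH_f.
\end{split}
\]
Combining these with Lemma~\ref{lem:change}(ii) for the metric \(g_v\), we obtain
\[
\begin{split}
 w^{2\gamma}\Scal_{\hat f}^\lambda(\hat g)={}&\Scal_f^\lambda(g)+2v(p)+p^2+\dot y^2+y^2\bigl(|B|^2+b_\lambda(\nu f)^2\bigr)\\
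 &+2\langle\nabla'\log\beta,\nabla'(m-\log\beta)\rangle+(1+\gamma)|d\log w|_{g_v}^2.
\end{split}
\]
Both \(\beta\) and \(e^m/\beta=\psi\beta^{-1}(1-\psi^2)^{-1/2}\) are increasing functions of \(\psi\). Hence the inner product is nonnegative. Next,
\[
 |B|^2+b_\lambda(\nu f)^2\ge\frac{H^2}{n-1}+b_\lambda(\nu f)^2\ge\gamma H_f^2,
\]
and \(|d\log w|_{g_v}^2\ge(\nu\beta)^2=y^2\dot y^2/\beta^2\) gives
\[
 \dot y^2+\tfrac12|d\log w|_{g_v}^2\ge\frac{\dot y^2}{2\beta^2}.
\]
Finally, by Cauchy--Schwarz,
\[
 \frac{\dot y^2}{2\beta^2}+\gamma(yH_f)^2\ge\frac{\gamma p^2}{1+2\gamma\beta^2}\ge(\gamma-2\beta^2)p^2.
\]
Since \(1+\gamma=1/(1-\lambda)\), the proposition follows.
\end{proof}

\subsection{Doubling}

The next lemma is a weighted form of the doubling construction of Gromov--Lawson \cite{GL80a}.

\begin{lemma}\label{lem:double}
Let \((\Omega,g,f)\) be compact with smooth boundary, and let \(\omega<\omega'\) be smooth functions. Suppose
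\begin{equation}\label{eq:robin}
 \int_\Omega\bigl(4|d\phi|^2+\omega\phi^2\bigr)+2\int_{\partial\Omega}H_f\phi^2\ge0
 \qquad\text{for all }\phi\in C^\infty(\Omega).
\end{equation}
Then the double \(D\Omega\) carries a metric \(g'\), a function \(f'\), and a smooth \(1\)-Lipschitz map \(\pi:D\Omega\to\Omega\) such that
\[
 \Scal_{f'}^0(g')\ge\bigl(\Scal_f^0(g)-\omega'\bigr)\circ\pi.
\]
The map \(\pi\) can be taken arbitrarily close to the folding map.
\end{lemma}

\begin{proof}
With \(\omega'\) in place of \(\omega\), the form in \eqref{eq:robin} is coercive on \(H^1(\Omega)\). It therefore stays nonnegative when \(H_f\) is replaced by \(H_f-\delta\) for a small \(\delta>0\). A first eigenfunction on each component gives a function \(\varphi>0\) with
\[
 -4\Delta_f\varphi+\omega'\varphi\ge0,\qquad2\nu\varphi+(H_f-\delta)\varphi=0\quad\text{on }\partial\Omega.
\]
Put \(F=f-2\log\varphi\). Then \(H_F=\delta\), and \(\Scal_F^0(g)\ge\Scal_f^0(g)-\omega'\) by Lemma~\ref{lem:change}(i).

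Write \(g=dr^2+g_r\) on a collar whose level sets have \(H_F\ge\delta/2\) with respect to \(-\partial_r\). For small \(s_0\), let \(\chi\) be the smooth even function with \(\chi(s)=|s|\) for \(|s|\ge s_0\) and
\[
 \chi'(s)=\tanh\bigl(\tan(\pi s/2s_0)\bigr)\qquad\text{for }|s|<s_0.
\]
Then \(|\chi'|\le1\) and \(\chi''\ge(1-\chi'^2)/s_0\). On the doubled collar put
\[
 \pi(s,x)=(\chi(s),x),\qquad g'=ds^2+g_{\chi(s)},\qquad f'=F\circ\pi,
\]
and use the folding map elsewhere. By \eqref{eq:level},
\[
 \Scal_{f'}^0(g')-\Scal_F^0(g)\circ\pi=2\chi''H_F-(1-\chi'^2)\bigl(2\partial_rH_F-H_F^2-|B|^2\bigr).
\]
This is nonnegative when \(s_0\) is small.
\end{proof}

\section{Stretching a band}\label{sec:stretch}

On a closed weighted manifold there are \(r_0,C_0>0\) such that, for \(r\le r_0\),
\begin{equation}\label{eq:field}
 \xi_{x,r}=\frac1{2r}\nabla\dist(x,\cdot)^2
 \qquad\text{satisfies}\qquad|\Div_f\xi_{x,r}|\le\frac{C_0}{r}\quad\text{on }B_r(x).
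\end{equation}

\begin{proposition}\label{prop:stretch}
Let \((M,g,f)\) be closed and \(0\le\lambda<1/n\). Let \(t\) be smooth with \(|dt|\le1\), and let \(\ell,\delta>0\) and \(L\ge1\). There are a metric \(g'\ge g\), smooth functions \(f'\) and \(t'\), and \(\lambda'\in[0,\lambda]\) with \(\lambda'\ge\lambda-\delta\), such that
\begin{enumerate}
\item[(i)] \(|dt'|_{g'}\le1\), and \(\pm t'>L\) wherever \(\pm t\ge\ell\);
\item[(ii)] \(\Scal_{f'}^{\lambda'}(g')\ge\Scal_f^\lambda(g)-(1-\lambda)\pi^2\ell^{-2}-5\delta\) on \(\{|t'|\le L\}\).
\end{enumerate}
\end{proposition}

\begin{proof}
We construct a function \(u\) and apply Proposition~\ref{prop:pointwise} to it. The constants \(c,C\) below do not depend on the parameters \(\kappa\) and \(\eps\).

\step{Step 1: The capillary equation.}
Choose \(\ell_1<\ell\) with \(\pi^2\ell_1^{-2}<\pi^2\ell^{-2}+\delta\). Put
\[
 \alpha=\frac{\pi}{2\ell_1},\qquad r=\min\{r_0,\ell-\ell_1\},\qquad\Lambda=2+\frac{C_0}r.
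\]
Truncate the function \(-2(1-\lambda)\alpha\tan(\alpha s)\), \(|s|<\ell_1\), at height \(\pm\Lambda\). Extend it by constants, mollify it, and compose it with \(t\). This gives a smooth \(h\) with \(|h|\le\Lambda\), with \(h=\mp\Lambda\) where \(\pm t\ge\ell_1\), and with
\begin{equation}\label{eq:h}
 \frac{h^2}{1-\lambda}-2|dh|\ge-(1-\lambda)\pi^2\ell^{-2}-\delta.
\end{equation}
For \(0<\kappa\le1\), consider the equation
\begin{equation}\label{eq:jang}
 \Div_f(\psi\nabla u)=h+\kappa u,\qquad\psi=(1+|du|^2)^{-1/2}.
\end{equation}
The maximum principle gives \(\kappa|u|\le\Lambda\). Let \(\Gamma\subset M\times\R\) be the graph of \(u\), with unit normal \(\mathbf n\), second fundamental form \(A\), and weighted area measure \(dA=\psi^{-1}d\mu_f\). Vertical translation gives the Jacobi equation
\[
 \Delta_f^\Gamma\psi=-\bigl(|A|^2+(\operatorname{Ric}+\nabla^2f)(\mathbf n,\mathbf n)\bigr)\psi-\psi^2\langle du,dh\rangle-\kappa(1-\psi^2).
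\]
Evaluating it at a minimum of \(\psi\) gives the second of the estimates
\begin{equation}\label{eq:psi}
 \Delta_f^\Gamma\psi\le C\psi,\qquad\psi\ge c\kappa.
\end{equation}
These estimates also hold with \(h\) replaced by \(sh\), \(0\le s\le1\). The linearized operator is invertible because \(\kappa>0\). The continuity method therefore gives a smooth solution of \eqref{eq:jang}.

Suppose \(t(x)\le-\ell\), so that \(h=\Lambda\) on \(B_r(x)\). The function \(\bar u=-(r^2-\dist(x,\cdot)^2)^{1/2}\) has infinite slope at \(\partial B_r(x)\), so \(u-\bar u\) attains its maximum at an interior point \(x'\). We have \(\nabla\bar u/\sqrt{1+|d\bar u|^2}=\xi_{x,r}\). Thus \(\Lambda+\kappa u(x')\le C_0/r\), and \(u(x)\le u(x')\). Arguing in the same way at the other end, we obtain
\begin{equation}\label{eq:sign}
 \pm\kappa u\ge2\qquad\text{where }\pm t\ge\ell.
\end{equation}

Write \(\Gamma(z,s)=\Gamma\cap\{|u-z|\le s\}\). Testing \eqref{eq:jang} with the truncation of \(u-z\) at \(\pm2\) shows that \(\Gamma(z,2)\) has area at most \(C\). Embed \(M\) isometrically in a Euclidean space. Then \(\Gamma\) has uniformly bounded mean curvature, and the Michael--Simon inequality \cite{MS} gives
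\begin{equation}\label{eq:sobolev}
 \|\xi\|_{L^{2n/(n-2)}(\Gamma)}^2\le C\int_\Gamma\bigl(|\nabla\xi|^2+\xi^2\bigr)\,dA.
\end{equation}
Let \(q=(n-2)/(n-1)\), and let \(\zeta=\zeta(u)\) be a cutoff equal to one on \(\Gamma(z,1)\) and supported in \(\Gamma(z,2)\). Since \(q<1\), testing the first inequality of \eqref{eq:psi} with \(\zeta^2\psi^{q-1}\) gives
\[
 \int_\Gamma|\nabla(\zeta\psi^{q/2})|^2\,dA\le C\int_{\Gamma(z,2)}\psi^q\,dA.
\]
By \eqref{eq:sobolev}, H\"older's inequality and the area bound,
\begin{equation}\label{eq:moser}
 \|\psi\|_{L^{n/(n-1)}(\Gamma(z,1))}\le C\int_{\Gamma(z,2)}\psi\,dA=C\mu_f(\{|u-z|\le2\}).
\end{equation}

\step{Step 2: Choice of the parameters.}
Let \(\mathfrak m_\kappa\) be the push-forward of \(\mu_f\) under \(\kappa u\). Along a sequence \(\kappa\to0\), these measures converge weakly to a measure \(\mathfrak m\) on \([-\Lambda,\Lambda]\). Its distribution function is differentiable almost everywhere. Fix a point of differentiability \(s_0\), which we may take as close to \(0\) as we wish. With \(c\) as in \eqref{eq:psi}, put
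\[
 c_1=\frac{c}{1+c},\qquad J=\Bigl[s_0-\frac{2L\eps}{c_1},\,s_0+\frac{2L\eps}{c_1}\Bigr],\qquad U=\{\kappa u\in J^\circ\}.
\]
By differentiability at \(s_0\), the largest atom of \(\mathfrak m\) in \(J\) has mass \(o(\eps)\) as \(\eps\to0\). For fixed \(\eps\), weak convergence gives
\[
 \limsup_{\kappa\to0}\,\sup_{s\in J}\mathfrak m_\kappa([s-2\kappa,s+2\kappa])\le\max_{s\in J}\mathfrak m(\{s\}).
\]
By \eqref{eq:moser}, we can therefore choose \(\kappa=\kappa(\eps)\le\eps\) so that
\begin{equation}\label{eq:small}
 \sup_{\kappa z\in J}\|\psi/\eps\|_{L^{n/(n-1)}(\Gamma(z,1))}=o(1)\qquad\text{as }\eps\to0.
\end{equation}

\step{Step 3: The curvature estimate.}
Define \(v,\beta,w,\hat g,\hat f\) by \eqref{eq:data}. Write \(\hat\Scal=\Scal_{\hat f}^\lambda(\hat g)\), and let \(\sigma_1\) be the function \(\Scal_f^\lambda(g)-(1-\lambda)\pi^2\ell^{-2}\). We have \(p=\sqrt{1-\eps^2}\,(h+\kappa u)\). Since \(v(u)\ge0\), it follows that \(v(p)\ge-|dh|\). If \(|s_0|\) and \(\eps\) are small, Proposition~\ref{prop:pointwise} and \eqref{eq:h} give
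\[
 w^{2\gamma}\hat\Scal\ge\sigma_1-2\delta-C\beta^2+\tfrac12|d\log w|_{g_v}^2\qquad\text{on }U.
\]
Fix \(w_0>1\) with \((w_0^{2\gamma}-1)\sup|\sigma_1-5\delta|\le\delta\). On \(\{w\le w_0\}\) we have \(C\beta^2\le C\eps^2w_0^2\le\delta\) for small \(\eps\). Since \(\gamma\le1/(n-1)\), we conclude that on \(U\)
\begin{equation}\label{eq:deficit}
 w^{2\gamma}(\hat\Scal-\sigma_1+5\delta)\ge\delta+\tfrac12|d\log w|_{g_v}^2-P,
 \qquad P=Cw^{2/(n-1)}\mathbf 1_{\{w>w_0\}}.
\end{equation}

We claim that, for \(\phi\in C_c^\infty(U)\),
\begin{equation}\label{eq:form}
 \int P\phi^2\,d\mu_f\le o(1)\int\bigl(|d\phi|_{g_v}^2+|d\log w|_{g_v}^2\phi^2+\phi^2\bigr)\,d\mu_f.
\end{equation}
On \(\{w\ge\sqrt{w_0}\}\), the formula for \(\beta^2\) gives \(\beta\le C\psi\), that is, \(w\le C\psi/\eps\). So \eqref{eq:small} yields \(\|P\|_{L^{n/2}(\Gamma(z,1))}=o(1)\), uniformly for \(\kappa z\in J\). Choose a cutoff \(\zeta(w)\) equal to zero for \(w\le\sqrt{w_0}\) and to one for \(w\ge w_0\). Put \(\xi=\zeta(w)\sqrt\beta\,\phi\). Use \(\psi\le\beta\), a partition of unity in the height, H\"older's inequality and \eqref{eq:sobolev} to get
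\[
 \int P\phi^2\,d\mu_f\le\int_\Gamma P\xi^2\,dA\le o(1)\int_\Gamma\bigl(|\nabla\xi|^2+\xi^2\bigr)\,dA.
\]
The inverse of the graph metric is \(g^{-1}-\psi^2\nabla u\otimes\nabla u\le g_v^{-1}\). Also \(\beta\,dA\le C\,d\mu_f\) on the support of \(\xi\). This proves \eqref{eq:form}.

\step{Step 4: The new weight and coordinate.}
Fix \(0<a\le1\) so small that the number \(\lambda'\) of Lemma~\ref{lem:change}(i) is at least \(\lambda-\delta\). For \(\varphi=w^{\gamma/2}\phi\), equations \eqref{eq:measure} and \eqref{eq:deficit} give
\[
\begin{split}
 &\eps\int\bigl(a|d\varphi|_{\hat g}^2+(\hat\Scal-\sigma_1+5\delta)\varphi^2\bigr)e^{-\hat f}d\mu_{\hat g}\\
 &\quad=\int\Bigl(a\bigl|d\phi+\tfrac\gamma2\phi\,d\log w\bigr|_{g_v}^2+w^{2\gamma}(\hat\Scal-\sigma_1+5\delta)\phi^2\Bigr)d\mu_f\\
 &\quad\ge\int\Bigl(\tfrac a2|d\phi|_{g_v}^2+\tfrac14|d\log w|_{g_v}^2\phi^2+\delta\phi^2-P\phi^2\Bigr)d\mu_f.
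\end{split}
\]
By \eqref{eq:form}, this is nonnegative for all \(\phi\in C_c^\infty(U)\) once \(\eps\) is small.

Set \(g'=\hat g\) and \(t'=c_1(\kappa u-s_0)/\eps\), so that \(U=\{|t'|<2L\}\). Choose a smooth domain that is compactly contained in \(U\) and contains \(\{|t'|\le L\}\) in its interior. First Dirichlet eigenfunctions on its components give a positive function \(\varphi\) with
\[
 -a\Delta_{\hat f}^{\hat g}\varphi+(\hat\Scal-\sigma_1+5\delta)\varphi\ge0.
\]
Modify \(\varphi\) away from \(\{|t'|\le L\}\) so that it is smooth and positive on \(M\). Then (ii) holds for \(f'=\hat f-\frac a2\log\varphi\), by Lemma~\ref{lem:change}(i).

Finally, \eqref{eq:psi} gives
\[
 |du|_{\hat g}\le|du|_{g_v}=\beta|du|\le\frac\beta\psi\le1+\frac{\eps}{c\kappa}.
\]
Since \(\kappa\le\eps\), we get \(|dt'|_{g'}\le1\). The rest of (i) follows from \eqref{eq:sign} when \(|s_0|\) and \(\eps\) are small.
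\end{proof}

\section{Smooth domains near singular bubbles}\label{sec:domains}

\subsection{Bubbles and their singular sets}

Let \((M,g,f)\) be closed and let \(h\) be smooth. An \emph{\(h\)-bubble} is a minimizer of
\[
 P_f(E)-\int_Eh
\]
among all sets of finite perimeter, where \(P_f\) is the weighted perimeter. We take \(E\) closed, with \(\partial E\) equal to the support of its perimeter measure.

We use the standard theory of such minimizers \cite{Maggi,Simon}. Bubbles exist. The boundary is smooth, with \(H_f=h\), outside a closed set \(\sing E\) of dimension at most \(n-8\). Under a uniform bound on \(|h|\), bubbles satisfy uniform density estimates and are precompact, also after rescaling. Limits of singular points are singular. A boundary point is regular if it has a tangent cone contained in a half-space.

Three elementary comparisons will be needed.
\begin{enumerate}
\item[(B1)] If \(E\) is an \(h\)-bubble, \(E'\) is an \(h'\)-bubble and \(h\le h'\), then \(E\cup E'\) is an \(h'\)-bubble. This follows from submodularity of the perimeter.
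\item[(B2)] If \(r\le r_0\) and \(h>C_0/r\) on \(B=B_r(x)\), then \(B\subset E\). Indeed, by \eqref{eq:field} and the divergence theorem, \(P_f(E\cup B)\le P_f(E)+(C_0/r)\mu_f(B\setminus E)\). Likewise \(B\cap E=\emptyset\) if \(h<-C_0/r\) on \(B\).
\item[(B3)] Every Lipschitz function \(\xi\ge0\) satisfies
\[
 \int_{\partial E}\xi\le\int_E\bigl(|d\xi|+h\xi\bigr).
\]
To see this, compare \(E\) with \(E\setminus\{\xi>s\}\), integrate in \(s\), and use the coarea formula.
\end{enumerate}

The next lemma rests on the smallness of the combined singular set of a nested family of bubbles. Much sharper estimates of this kind are due to Chodosh--Mantoulidis--Schulze \cite{CMS}; we need only porosity.

\begin{lemma}\label{lem:greedy}
Let \(|h|\le\Lambda\) and \(\delta>0\). There are a smooth function \(\chi:M\to[0,1]\) with \(\mu_f(\spt\chi)<\delta\) and an \((h+2\Lambda\chi)\)-bubble \(E\) such that \(\chi=1\) on \(\sing E\).
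\end{lemma}

\begin{proof}
Consider a nested family of bubbles whose prescribed functions are bounded by \(3\Lambda\). Let \(S\) be the union of their singular sets.

\step{Claim:} there are \(c,r_1>0\), independent of the family, such that every ball \(B_r(x)\) with \(x\in S\) and \(r\le r_1\) contains a ball of radius \(cr\) disjoint from \(S\).
\medskip

Otherwise there are families, points \(x_j\in\sing E_j\) and radii \(r_j\to0\) such that the corresponding sets \(S_j\), rescaled by \(r_j^{-1}\) about \(x_j\), become dense in the unit ball. A subsequence of the rescaled \(E_j\) converges to a perimeter minimizer \(E\subset\R^n\) with \(0\in\partial E\). Choose a regular point \(y\in\partial E\cap B_{1/2}\). It is a limit of singular points of members \(E_j'\) of the same families. So it is a singular point of a limit \(E'\) with \(E'\subset E\) or \(E'\supset E\). A tangent cone to \(\partial E'\) at \(y\) then lies in a half-space. This is a contradiction, and the claim follows.

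The claim says that \(S\) is uniformly porous. By the usual iteration over scales, the \(2r\)-neighborhood of \(S\) has measure at most \(Cr^\alpha\), with \(C,\alpha>0\) independent of the family. Fix \(r\) with \(Cr^\alpha<\delta\).

Start with \(\chi_0=0\) and an \(h\)-bubble \(E_0\). Suppose \(\chi_j\) and \(E_j\) have been chosen, and \(\chi_j(x_j)<1\) for some \(x_j\in\sing E_j\). Increase \(\chi_j\) on a compact subset of \(B_{2r}(x_j)\) to a smooth function \(\chi_{j+1}\le1\) equal to one on \(B_r(x_j)\). By (B1), there is an \((h+2\Lambda\chi_{j+1})\)-bubble \(E_{j+1}\supset E_j\). The points \(x_j\) are \(r\)-separated, so the process stops. The final function is supported in the \(2r\)-neighborhood of the singular set of the nested family \(\{E_j\}\).
\end{proof}

\subsection{Smoothing}

The following is a weighted and localized form of Gromov's smoothing \cite{Gromov2014}; see also Bi--Zhu \cite{BZsmooth}.

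\begin{lemma}\label{lem:smooth}
Let \(E\) be an \(h\)-bubble with \(h>0\) on \(\sing E\). Let \(F\) be a compact smooth domain in the regular part of \(\partial E\) whose interior contains \(\partial E\cap\{h\le0\}\). There are compact smooth domains \(E_j\subset E^\circ\) with the following properties.
\begin{enumerate}
\item[(i)] Each compact subset of \(E^\circ\) lies in \(E_j\) for large \(j\).
\item[(ii)] \(\partial E_j\) consists of a hypersurface parallel to \(F\), at a distance tending to zero, and a part on which \(H_f>0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Call a smooth function \(w\) \emph{mean convex} at a point if
\[
 \operatorname{tr}_\Pi\nabla^2w>\langle df,dw\rangle
\]
for every tangent hyperplane \(\Pi\) there. A regular level set of such a function has \(H_f>0\). Conversely, if a regular level set of \(w\) has \(H_f>0\) at a point, then \(e^{Kw}\) is mean convex there for large \(K\). A regularized maximum \cite[Lemma I.5.18]{Demailly} of mean convex functions is mean convex. Indeed, its gradient is a convex combination of the gradients, and its Hessian is at least the same combination of the Hessians.

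Choose compact domains \(F_1,F_2\) in the regular part with \(F\subset F_1^\circ\) and \(F_1\subset F_2^\circ\). Let \(d\) be the distance to \(\partial E\) on \(E\). Fix a small \(s>0\) and put \(E^s=\{d\ge s\}\). Say that a point lies \emph{over} each of its nearest points in \(\partial E\). Near the part of \(\{d=s\}\) over \(F_2\), nearest points are unique and \(d\) is smooth.

Let \(x\in\{d=s\}\) lie over \(y\notin F^\circ\). A ball in \(E\) touches \(\partial E\) at \(y\), so \(y\) is regular. Bend \(\partial E\) slightly outward near \(y\), strictly decreasing its second fundamental form at \(y\). The bent hypersurface has no focal point on the closed segment from \(y\) to \(x\). Its distance function \(d_x\) is smooth near \(x\), with \(d_x\ge d\) and \(d_x(x)=s\). Along the segment, the Riccati equation shows that \(H_f\) decreases at most at a bounded rate. Since \(h\) has a positive lower bound on \(\partial E\setminus F^\circ\), the level set of \(-d_x\) has \(H_f>0\) at \(x\) if \(s\) and the bending are small. Hence, for large \(K\) and small \(\eta>0\), the function
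\[
 w_x=\exp\bigl(K(s-d_x-\dist(x,\cdot)^4)\bigr)-1+\eta
\]
is mean convex on a small closed ball \(B_x\), positive at \(x\), and negative on \(E^s\cap\partial B_x\).

Choose finitely many such functions \(w_1,\dots,w_m\) whose positive sets cover the compact part of \(\{d=s\}\) lying over \(\partial E\setminus F_1^\circ\). Take their balls so small that they contain no point over \(F\). On a thin neighborhood of the part of \(\{d=s\}\) over \(F_2\), put
\[
 w_0=e^{K(s-d)}-1+\eta(1-2\zeta),
\]
where \(\zeta\) is a cutoff equal to zero over \(F_1\) and to one over \(\partial F_2\). For large \(K\) and small \(\eta\), the function \(w_0\) is mean convex except possibly over \(F^\circ\).

Each \(w_i\) is negative on the part of the frontier of its domain that lies in \(E^s\). So a sufficiently fine regularized maximum \(w\) of \(w_0,\dots,w_m\) is smooth where it is positive on \(E^s\). It is positive on \(\{d=s\}\), and over \(F\) it is a function of \(d\). Remove from \(E^s\) the set \(\{w>c\}\), where \(c>0\) is a small regular value. This gives a compact smooth domain with \(H_f>0\) except possibly over \(F\). Now let \(s\) and the sizes of all the neighborhoods tend to zero.
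\end{proof}

\subsection{The boundary inequality}

\begin{proposition}\label{prop:domain}
Let \((M,g,f)\) be a weighted manifold without boundary, and let \(t\) be smooth with \(|dt|\le1\). Let \(\eta>0\) and \(\ell=4+3/\eta\), and assume \(\{t\le\ell\}\) is compact. Let \(\omega>0\) be smooth, with \(\omega>2\eta\) on \(\{1\le t\le2\}\). There is a compact smooth domain \(E\) with \(\{t\le0\}\subset E^\circ\) and \(E\subset\{t<\ell\}\) such that
\begin{equation}\label{eq:domain}
 \int_{E\cap\{t>0\}}\bigl(4|d\phi|^2+\omega\phi^2\bigr)+2\int_{\partial E}H_f\phi^2\ge0
 \qquad\text{for all }\phi\in C^\infty(E).
\end{equation}
\end{proposition}

\begin{proof}
Only a neighborhood of \(\{t\le\ell\}\) matters. Embed a compact one in a closed manifold and extend the data, with \(t>\ell\) on the added part. Thus we may assume that \(M\) is closed.

\step{Step 1: Choice of the bubble.}
Put
\[
 \Phi(s)=\begin{cases}0,&s\le1,\\ \eta(s-1),&1\le s\le2,\\ 3/(\ell-2-s),&2\le s<\ell-2,\\ \infty,&s\ge\ell-2.\end{cases}
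\]
Where \(\Phi\) is finite, \(2\Phi'-\frac23\Phi^2\le2\eta\mathbf 1_{[1,2]}\). Fix \(r=\min\{r_0,1/4\}\) and \(\Lambda>C_0/r\). Let \(h_-\) be a fine mollification of \(\min\{\Phi,\Lambda\}\), composed with \(t\). It is supported in \(\{t>3/4\}\) and equals \(\Lambda\) on \(\{t\ge\ell-2\}\). For some \(\vartheta<1\),
\begin{equation}\label{eq:hminus}
 2|dh_-|-\tfrac23h_-^2\le\vartheta\omega.
\end{equation}
Let \(0\le h_+\le\Lambda\) be smooth, equal to \(\Lambda\) on \(\{t\le1/2\}\) and to zero on \(\{t\ge3/4\}\). Put \(h=h_+-h_-\). By (B2), every \(h\)-bubble contains \(\{t\le1/4\}\) and is disjoint from \(\{t\ge\ell-1\}\).

Let \(\chi\) and \(E_*\) be given by Lemma~\ref{lem:greedy}, and put \(h_*=h+2\Lambda\chi\). Then \(h_*>0\) on \(\sing E_*\). As \(\delta\to0\), the sets \(E_*\) subconverge to \(h\)-bubbles. By the density estimates, for small \(\delta\),
\[
 \{t\le1/8\}\subset E_*^\circ,\qquad E_*\subset\{t<\ell\}.
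\]

\step{Step 2: The inequality on the bubble.}
Let \(\phi\) be Lipschitz, and write \(E_*'=E_*\cap\{t>1/2\}\). Choose a cutoff \(\zeta\) supported in \(\{t>1/2\}\) and equal to one on \(\spt h_-\). Apply (B3) to \(\xi=h_-\phi^2\). Using \eqref{eq:hminus} and \(4h_-|\phi||d\phi|\le3|d\phi|^2+\frac43h_-^2\phi^2\), we find
\[
\begin{split}
 2\int_{\partial E_*}h_-\phi^2&\le\int_{E_*}\Bigl(4h_-|\phi||d\phi|+\bigl(2|dh_-|-2h_-^2+4\Lambda^2\chi\zeta\bigr)\phi^2\Bigr)\\
 &\le\int_{E_*'}\bigl(3|d\phi|^2+\vartheta\omega\phi^2\bigr)+4\Lambda^2\int_{E_*}\chi\zeta\phi^2.
\end{split}
\]
Apply the Sobolev inequality on \(M\) to the BV function \(\zeta\phi^2\mathbf 1_{E_*}\), and bound its jump part by (B3). With H\"older's inequality this gives
\[
 \int_{E_*}\chi\zeta\phi^2\le C\delta^{1/n}\int_{E_*'}\bigl(|d\phi|^2+\phi^2\bigr),
\]
where \(C\) is independent of \(\delta\). For small \(\delta\) there is therefore \(\vartheta'<1\) such that
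\begin{equation}\label{eq:singular}
 2\int_{\partial E_*}h_-\phi^2\le\vartheta'\int_{E_*'}\bigl(4|d\phi|^2+\omega\phi^2\bigr).
\end{equation}
This extends to all \(\phi\in H^1(E_*^\circ\cap\{t>0\})\), with traces taken on the regular part. To see this, truncate \(\phi\), multiply it by cutoffs that vanish near \(\sing E_*\) and have energy tending to zero, and approximate near the smooth boundary. Such cutoffs exist because \(\dim\sing E_*\le n-8\).

\step{Step 3: Passage to a smooth domain.}
Apply Lemma~\ref{lem:smooth} to the \(h_*\)-bubble \(E_*\). We claim that \(E=E_j\) has the required properties for large \(j\). The inclusions are clear. If \eqref{eq:domain} fails along a subsequence, there are functions \(\phi_j\) with
\[
 \int_{E_j\cap\{t>0\}}\bigl(4|d\phi_j|^2+\omega\phi_j^2\bigr)<2\int_{\partial E_j}\max\{-H_f,0\}\,\phi_j^2=1.
\]
A further subsequence converges locally weakly to some \(\phi\in H^1(E_*^\circ\cap\{t>0\})\) with \(\int(4|d\phi|^2+\omega\phi^2)\le1\). The boundary integrals are supported over \(F\), where \(\partial E_j\) converges smoothly to \(\partial E_*\). Compactness of the trace there gives
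\[
 1=2\int_{\partial E_*}\max\{-h_*,0\}\,\phi^2\le2\int_{\partial E_*}h_-\phi^2.
\]
This contradicts \eqref{eq:singular}.
\end{proof}

\section{Cube inequality}\label{sec:cube}

\subsection{Proofs of Theorems B and D}

\begin{proof}[Proof of Theorem B]
By decreasing \(\lambda\) slightly, we may assume \(\lambda<1/n\). Choose \(\ell_i<d_i/2\) close to \(d_i/2\). Smoothing the distance to \(B_i^-\) gives functions \(t_i\) with \(|dt_i|<1\) and \(\pm t_i>\ell_i\) on \(B_i^\pm\). Embed \(X\) in a closed \(n\)-manifold \(M_0\) and extend \(f\) and the \(t_i\). Extend \(g\) so that \(|dt_i|\le1\) everywhere. Fix a small \(\eta>0\) and put \(\ell=4+3/\eta\).

\step{Step 1: Stretching.}
Apply Proposition~\ref{prop:stretch} to \(t_1,\dots,t_k\) in turn, with \(L=\ell+1\) and small \(\delta\). Each application increases the metric, so it preserves the gradient bounds of the other functions. We obtain a metric \(g_0\ge g\), a weight \(f_0\), and new functions \(t_i\) with
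\[
 |dt_i|_{g_0}\le1,\qquad\pm t_i>\ell+1\quad\text{on }B_i^\pm,
\]
and
\begin{equation}\label{eq:box}
 \Scal_{f_0}^0(g_0)\ge\sigma_*-\eps/2\qquad\text{on }X\cap\{|t_i|\le\ell\text{ for all }i\}.
\end{equation}

\step{Step 2: Doubling.}
We construct closed weighted \(n\)-manifolds \((M_i,g_i,f_i)\) and smooth \(1\)-Lipschitz maps \(\pi_i:M_i\to M_0\), starting with \(\pi_0=\mathrm{id}\). Given \(M_{i-1}\), put \(t=t_i\circ\pi_{i-1}\). Apply Proposition~\ref{prop:domain} with \(\omega=3\eta\) to \(t\) and to \(-t\), obtaining domains \(E_+\) and \(E_-\). Their boundaries lie in \(\{t>0\}\) and \(\{t<0\}\), respectively. Thus \(\Omega=E_+\cap E_-\) is a smooth domain in \(\{|t|<\ell\}\). Adding the two inequalities \eqref{eq:domain} gives \eqref{eq:robin} on \(\Omega\).

Let \(M_i=D\Omega\), with the data of Lemma~\ref{lem:double} for \(\omega'=4\eta\), and put \(\pi_i=\pi_{i-1}\circ\pi\). After \(k\) steps,
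\[
 \Scal_{f_k}^0(g_k)\ge\Scal_{f_0}^0(g_0)\circ\pi_k-4k\eta,\qquad|t_i\circ\pi_k|<\ell\quad\text{for all }i.
\]
The faces \(B_i^\pm\) cover \(\partial X\), so the image of \(\pi_k\) misses \(\partial X\). Hence \(N=\pi_k^{-1}(X)\) is a union of components of \(M_k\). By \eqref{eq:box} it has the required curvature bound if \(4k\eta\le\eps/2\).

\step{Step 3: The cobordism class.}
At the \(i\)-th doubling, choose a smooth function \(w_i\) on \(M_{i-1}\) with regular values \(\pm1\), such that \(\Omega=\{|w_i|\le1\}\) and \(\pm w_i>1\) outside \(E_\pm\). Then \(M_i\) is identified with the regular zero set of
\[
 G_i(x,\theta_i)=w_i(x)-\cos\theta_i\qquad\text{on }M_{i-1}\times S^1.
\]
Inductively, \(M_i\subset M_0\times\T^i\). We may take each \(\pi_i\) so close to the projection to \(M_0\) that the two maps are homotopic and at distance less than one.

It follows that \(\pm G_i>0\) at the points of \(M_{i-1}\times S^1\) lying over \(B_i^\pm\). Extend \(G_i\) smoothly to \(M_0\times\T^k\), independently of \(\theta_{i+1},\dots,\theta_k\), with \(\pm G_i>0\) on \(B_i^\pm\times\T^k\). Then \(N\) is the regular zero set of \(G=(G_1,\dots,G_k)\) in \(X\times\T^k\). The linear homotopy from \(G\) to \(\tau\) has no zero on \(\partial X\times\T^k\). By transversality, \(N\) is framed cobordant to \(\tau^{-1}(0)\times\T^k\).
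\end{proof}

\begin{proof}[Proof of Theorem D]
By completeness, there is a smooth proper function \(t\), bounded below and negative on the given compact set, with \(|dt|\le1\). Put \(\omega=\frac13\Scal_f^0(g)\), and choose \(\eta>0\) with \(2\eta<\omega\) on \(\{1\le t\le2\}\). Let \(E\) be given by Proposition~\ref{prop:domain}. Lemma~\ref{lem:double} with \(\omega'=2\omega\), together with \eqref{eq:psc}, gives a metric of positive scalar curvature on \(DE\).

If \(M=Y\#M'\), take \(E\) to contain the \(Y\)-summand. Collapsing everything outside one copy of that summand gives a map \(DE\to Y\) of degree one. So a component of \(DE\) is rationally essential, contradicting \cite{OAI}.
\end{proof}

\subsection{Proofs of Theorems A and C}

We use the bordism form of the surgery theorem of Gromov--Lawson \cite{GL80b} and Schoen--Yau \cite{SY79}; see \cite[Theorem 1.5]{EF}.

\begin{theorem}\label{thm:surgery}
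Let \(Q\) be a closed connected manifold of dimension at least five. Suppose its stable tangent bundle lifts to a \(2\)-connected map \(Q\to\mathcal B\), where \(\mathcal B\to BO\) is a fibration. If \(Q\) is \(\mathcal B\)-bordant to a closed manifold of positive scalar curvature, then \(Q\) admits a metric of positive scalar curvature.
\end{theorem}

\begin{proof}[Proof of Theorem A]
Put \(Q=Y\times\T^k\). A metric of positive scalar curvature on \(Q\) lifts to a complete metric on \(Y\times\R^k\) with \(R\ge\sigma>0\). Large cubes in this cover violate (ii). Thus each of (ii) and (iii) implies (i).

Suppose (ii) fails. Theorem B with \(\lambda=1/n\), together with \eqref{eq:psc}, gives a closed manifold \(N\) of positive scalar curvature that is framed cobordant to \(Q\times\{0\}\) in \(Q\times\R^k\). The cobordism projects to \(Q\), by the identity on one end, and its tangent bundle is stably the pullback of \(TQ\). Theorem~\ref{thm:surgery} applies with \(\mathcal B\simeq Q\). Hence (i) fails.

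Suppose \(k=1\) and (iii) fails. Theorem D gives a domain \(E\) containing \(Y\times\{0\}\) in its interior such that \(DE\) has positive scalar curvature. Write \(E=\{|w|\le1\}\), where \(\pm1\) are regular values of \(w\), and \(w\) has the sign of the \(\R\)-coordinate outside \(E\). As in Step 3 above, \(DE=\{w=\cos\theta\}\) is framed cobordant to \(Y\times\{0\}\times S^1\). Again (i) fails.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let \(N\) be given by Theorem B. In case (i), the induced map \(N\to Y\times\T^k\) has nonzero degree, by cobordism invariance. Some component of \(N\) is therefore rationally essential. If \(\sigma_*>0\) and \(\eps<\sigma_*\), this contradicts \eqref{eq:psc} and \cite{OAI}.

In case (ii), a component of \(N\) maps to \(S^2\times\T^{n-2}\) with nonzero degree. We use \cite[Proposition 5.1]{BZ}, which covers all sufficiently negative \(\lambda\). By monotonicity in \(\lambda\), it says that a closed oriented manifold with such a map and \(\Scal_f^0\ge\sigma'>0\) has \(\operatorname{sys}_2\le8\pi/\sigma'\) with respect to the \(S^2\)-component. Take \(\sigma'=\sigma_*-\eps\), push cycles forward to \(X\) by the \(1\)-Lipschitz map, and let \(\eps\to0\).
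\end{proof}

\section{Stability in dimension eleven}\label{sec:eleven}

We need two further results.
\begin{enumerate}
\item[(R1)] On a closed oriented Riemannian \(12\)-manifold, fix a nonzero class in \(H_{11}(\,\cdot\,;\mathbb Z)\). After an arbitrarily \(C^\infty\)-small change of metric, every minimizing current in that class has a singular set of Hausdorff dimension less than one \cite[Theorem 1.2]{CMSW}.
\item[(R2)] Let \(\Sigma\) be a compact, locally perimeter minimizing boundary of dimension \(11\) in a manifold with \(R>0\). Then its regular part carries a complete metric and a weight with \(\Scal_f^0>0\). This is the conformal blow-up of Bi--Zhu, that is, \cite[Propositions 2.5 and 3.12, Remark 3.13 and Lemma 2.6]{BZ} with \(\lambda=0\), combined as in Step 4 of the proof of \cite[Proposition 4.7]{BZ}.
\end{enumerate}

\begin{proof}[Proof of Theorem E]
Perturb the metric on \(Y\times S^1\) as in (R1), keeping \(R>0\), and minimize area in the class of \(Y\). The lift of the minimizer to \(Y\times\R\) is the boundary of an integer-valued, locally bounded BV function that increases by one under the deck translation. A sublevel set of this function has a compact, locally minimizing boundary \(\Sigma\) separating the two ends.

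The singular set \(S\) of \(\Sigma\) is compact and has dimension less than one, so it is totally disconnected. Choose a neighborhood \(U\) of \(S\) that is a finite disjoint union of open sets, each contained in a coordinate ball. By (R2) and Theorem D, applied to each component, there is a compact smooth domain \(\Sigma_0\subset\Sigma\setminus S\) such that \(\Sigma\setminus U\subset\Sigma_0^\circ\) and \(D\Sigma_0\) has positive scalar curvature.

Modify a defining function of \(\Sigma\) in a small neighborhood of \(S\) disjoint from \(\Sigma_0\). This produces a smooth closed hypersurface
\[
 \Sigma'=\Sigma_0\cup\Sigma_1,\qquad\Sigma_1\subset U,\qquad\Sigma_0\cap\Sigma_1=\partial\Sigma_0=\partial\Sigma_1,
\]
which is framed cobordant to \(Y\) in \(Y\times\R\).

Let \(\pi=\pi_1Y\), let \(c:Y\to B\pi\) be the classifying map, and let \(p:\Sigma'\to B\pi\) be its composition with the projection. Since \(\Sigma_1\subset U\), we may homotope \(p\) so that it equals the constant map \(*\) on \(\Sigma_1\). Work in the spin bordism of \(B\pi\) if \(Y\) is spin, and in oriented bordism otherwise. Then
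\[
 [Y,c]-[Y,*]=[\Sigma',p]-[\Sigma',*]=[D\Sigma_0,\,p\cup*].
\]
The last equality comes from cancelling the two copies of \(\Sigma_1\) along \(\Sigma_1\times[0,1]\). The map \(p\cup*\) is \(p\) on one half of the double and constant on the other.

The right side is represented by a manifold of positive scalar curvature. So is \([Y,*]\): in the spin case \(\Omega_{11}^{\mathrm{Spin}}=0\), and in the oriented case this is proved in \cite{GL80b}. Therefore \([Y,c]\) has such a representative. Theorem~\ref{thm:surgery} applies with \(\mathcal B=B\pi\times B\mathrm{Spin}\) or \(B\pi\times BSO\), respectively. Hence \(Y\) admits a metric of positive scalar curvature. The last assertion follows from Theorem A.
\end{proof}

\begin{remark}
The dimension bound on \(S\) serves to make the map to \(B\pi\) null-homotopic near \(S\). We do not know how to arrange this in higher dimensions.
\end{remark}

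\end{document}
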